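\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\normalfont{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
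\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\fJ}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title[Classifying knotted handlebodies]{Classifying knotted handlebodies in the 5-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two handlebodies in $S^4$ with a common boundary become isotopic rel.\ boundary in $B^5$ if and only if they have the same compressing curves and determine the same Lagrangian in the second homotopy group of the complement of their boundary. We prove this in every genus, both smoothly and topologically. We then determine the range of the invariant. Topologically, every Lagrangian compatible with the compressing curves occurs. Smoothly, in genus at least 3, such a Lagrangian occurs exactly when its signature is divisible by 16.
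\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our results concern both smooth and topological embeddings. Topological embeddings and isotopies are always locally flat, all manifolds are oriented, and a handlebody is a 3--dimensional 1--handlebody.

Our aim is to decide when two handlebodies in $S^4$ become isotopic rel.\ boundary once their interiors are pushed into $B^5$, and to list the resulting isotopy classes. One necessary condition is evident.

\begin{definition}
Two handlebodies with common boundary $U$ are \emph{compressing curve equivalent} if the same curves on $U$ bound disks in both. Equivalently, the identity of $U$ extends to a homeomorphism between them.
\end{definition}

Budney and Gabai \cite{BG} constructed knotted 3--balls in $S^4$. They conjectured that in every genus there are compressing curve equivalent handlebodies in $S^4$ that are not isotopic rel.\ boundary. Hughes, Kim and Miller \cite{HKM} proved this for $g\ge2$, with a pair of handlebodies that stay distinct in $B^5$. Kim, Nahm and Tatsuoka \cite[Corollary 1.3]{KNT} then found infinitely many such handlebodies for each $g\geq1$. In the opposite direction, Hartman \cite{Hartman} showed that 3--balls with a common boundary always become isotopic in $B^5$, and Powell \cite{Powell} extended this to links of 3--balls. In positive genus, then, the earlier work produces examples. We give a complete invariant.

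Let $U\subset S^4$ be an unknotted surface of genus $g$ and put $\Lambda=\Z[t^{\pm1}]$. The $\Lambda$--module $P=\pi_2(S^4\setminus U)$ is free of rank $2g$ and carries the equivariant intersection form $\lambda$. A \emph{Lagrangian} is a direct summand of $P$ that equals its own orthogonal complement.

\begin{definition}
Let $H\subset S^4$ be a handlebody bounded by $U$, and push its interior into $B^5$. The \emph{Lagrangian of $H$} is
\[L(H)=\ker\big(P\to\pi_2(B^5\setminus H)\big).\]
\end{definition}

\begin{theorem}\label{mainthm}
Let $H_1,H_2\subset S^4$ be handlebodies of any genus with $\partial H_1=\partial H_2$, both smooth or both topological. With their interiors pushed into $B^5$, they are isotopic rel.\ boundary in that category if and only if they are compressing curve equivalent and $L(H_1)=L(H_2)$.
\end{theorem}

To describe the range of $L$, fix a smooth handlebody $H_0\subset S^4$ bounded by $U$ and put $L_0=L(H_0)$. Let $\cL_g$ be the set of Lagrangians with the same image as $L_0$ in $P/(1-t)P$. If $H$ is compressing curve equivalent to $H_0$, then $L(H)\in\cL_g$. Each $L\in\cL_g$ has an algebraically defined signature $\sigma(L)\in8\Z$ (Definition~\ref{def:sigma}).

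\begin{theorem}\label{thm:realize}
Let $L\in\cL_g$.
\begin{enumerate}
\item There is a topological handlebody $H\subset S^4$, compressing curve equivalent to $H_0$, with $L(H)=L$.
\item In $B^5$, this $H$ is topologically isotopic rel.\ boundary to a smooth handlebody if and only if $16\mid\sigma(L)$. The smooth handlebody is then unique up to smooth isotopy rel.\ boundary.
\item If $g\ge3$ and $16\mid\sigma(L)$, then $H$ can be chosen smooth in $S^4$.
\end{enumerate}
\end{theorem}

So the handlebodies in $S^4$ with the compressing curves of $H_0$ are classified, up to isotopy rel.\ boundary in $B^5$, by $\cL_g$ in the topological category. For $g\geq3$ they are classified by $\{L\in\cL_g: 16\mid\sigma(L)\}$ in the smooth category.

\begin{corollary}\label{cor}
Consider handlebodies in $S^4$ bounded by $U$, up to isotopy rel.\ boundary in $B^5$.
\begin{enumerate}
\item Smooth handlebodies that are topologically isotopic are smoothly isotopic.
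\item Non-isotopic handlebodies stay non-isotopic after boundary sum with any number of standard solid tori.
\item For every $g\ge1$, infinitely many classes of topological handlebodies with the compressing curves of $H_0$ contain no smooth submanifold of $B^5$.
\item For $g=1$, the classes of topological solid tori with the meridian of $H_0$ correspond bijectively to the pairs $p,r\in\Z[z]$ such that $p(4)=1$, $r(4)=0$, and $p$ and $zr$ generate the unit ideal.
\end{enumerate}
\end{corollary}

The obstruction in (iii) is the one behind Lashof's nonsmoothable 3--knot \cite{Lashof}; see also \cite{Galvin} for related nonsmoothable homeomorphisms. Part (i) of Theorem~\ref{thm:realize} is a short application of work of Conway and Powell \cite{CP}. The smooth statement takes most of our effort. It follows from the next theorem, which is an analogue for the pair $(S^4,U)$ of Wall's theorem on diffeomorphisms of 4--manifolds \cite{WallDiff}. Here a diffeomorphism acts on $P$ through a choice of lift to the infinite cyclic cover.

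\begin{theorem}\label{thm:diffeo}
For $g\ge2$, every isometry of $(P,\lambda)$ is induced by a diffeomorphism of $(S^4,U)$. For $g\ge3$, an isometry $A$ is induced by a diffeomorphism fixing $U$ pointwise if and only if $A\equiv\id \pmod{1-t}$ and $16\mid\sigma(AL_0)$.
\end{theorem}

The only genus restriction in the classification is the one in Theorem~\ref{thm:realize}(iii). We have not been able to remove it.

\begin{question}\label{question}
Let $g\in\{1,2\}$. Is every $L\in\cL_g$ with $16\mid\sigma(L)$ the Lagrangian of a smooth handlebody in $S^4$ that is compressing curve equivalent to $H_0$?
\end{question}

\section{Lagrangians and signatures}\label{sec:lag}

Write $S^4=B_+\cup_{S^3}B_-$ and let $S^3=H_0\cup_UH_0'$ be the standard genus--$g$ Heegaard splitting. By Lemma~\ref{lem:standard} below, this choice of $H_0$ loses no generality. Let $X$ be the exterior of $U$. Homology with $\Lambda$ coefficients is homology of the infinite cyclic cover, and a bar denotes the involution $t\mapsto t^{-1}$. For vectors $v=\sum_i (x_ie_i+y_if_i)$ and $v'=\sum_i(x_i'e_i+y_i'f_i)$ in a free module with basis $e_1,f_1,\ldots,e_g,f_g$, put
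\[\omega(v,v')=\sum_i\big(x_i\bar y_i'-t\,y_i\bar x_i'\big).\]
This form is nonsingular, and $\omega(v',v)=-t\,\overline{\omega(v,v')}$. The computation of $\lambda$ in the next lemma is known \cite[Lemma 6.1]{CP}, but we need the explicit basis.

\begin{lemma}\label{lem:model}
The module $P=H_2(X;\Lambda)$ has a basis in which $\lambda=(1-t^{-1})\omega$,
\[L_0=\langle e_1,\ldots,e_g\rangle,\qquad L_0':=L(H_0')=\langle f_1,\ldots,f_g\rangle.\]
There is a natural isomorphism $P/(1-t)P\cong H_1(U)$, which carries $L_0$ onto the kernel of $H_1(U)\to H_1(H_0)$. The exterior $V$ of $H_0$ in $B^5$ has $\pi_1(V)=\Z$, $H_2(V;\Lambda)=P/L_0$, and $H_k(V;\Lambda)=0$ for $k\geq3$.
\end{lemma}

\begin{proof}
The space $X$ consists of two 4--balls glued along shrunken copies of $H_0$ and $H_0'$. So $\pi_1(X)=\Z$, and the universal cover is a chain of balls glued alternately along $H_0$ and $H_0'$. By Mayer--Vietoris, $P=\Lambda\otimes(H_1(H_0')\oplus H_1(H_0))$. A curve corresponds to the sphere formed by disks that it bounds in $B_+$ and $B_-$.

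For two curves, the intersections in $B_+$ and in $B_-$ each give their linking number, with opposite signs. These contributions lie in the same sheet if the curves lie in the same handlebody, and in adjacent sheets otherwise. Let $e_i$ and $f_i$ come from the cores of the $i$th handles of $H_0'$ and $H_0$. After multiplying all the $f_i$ by one unit, we get $\lambda=(1-t^{-1})\omega$.

Duality gives $P/(1-t)P=H_2(X)\cong H^1(U)\cong H_1(U)$. Up to sign, this sends $e_i$ to the meridian of the $i$th handle of $H_0$.

Finally, write $B^5=B^4\times[-1,1]$ and push $H_0$ into $B^4\times\{0\}$. Then $V$ consists of two 5--balls glued along two pieces. One piece deformation retracts to $H_0$, and the other is contractible and contains $H_0'$. The same computation gives the homology of $V$ and shows that $L_0=\Lambda\otimes H_1(H_0')$. The case of $H_0'$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:standard}
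Every genus--$g$ handlebody in $S^4$ is ambiently isotopic to $H_0$, in its category.
\end{lemma}

\begin{proof}
A smooth handlebody is determined up to isotopy by a spine together with a normal line field. The spine unknots by general position, and the line field is standard along each edge because $\pi_1(S^2)=0$. A topological handlebody is bicollared, and its bicollar can be made smooth near a spine by straightening 0-- and 1--handles \cite[\S8.1]{FQ}. Shrinking the handlebody towards the spine reduces this case to the smooth one.
\end{proof}

Call a handlebody $H\subset B^5$ with $\partial H=U$ \emph{topologically boundary-parallel} if it is topologically isotopic rel.\ boundary to one pushed in from $S^4$. By isotopy extension, $L(H)$ is invariant under such isotopies. By Lemmas~\ref{lem:model} and~\ref{lem:standard}, $L(H)$ is a Lagrangian whose image in $H_1(U)$ is the kernel of $H_1(U)\to H_1(H)$. Moreover, the exterior $V$ of $H$ satisfies
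\begin{equation}\label{eq:V}
\pi_1(V)=\Z,\qquad H_2(V;\Lambda)=P/L(H)\cong\Lambda^g,\qquad H_k(V;\Lambda)=0\quad(k\ge3).
\end{equation}

For $L\in\cL_g$, the module $P/(L+L_0')$ has a square presentation matrix that is invertible at $t=1$. Given $v,v'\in P$, choose a nonzero $p\in\Lambda$ with $pv=\ell+\ell'$, where $\ell\in L$ and $\ell'\in L_0'$. Put
\[b_L(v,v')=\lambda(\ell,v')/p\ \in\ \Q(t)/\Lambda.\]
This is a skew-hermitian pairing on $P/(L+L_0')$. It is nonsingular, because $\omega$ is nonsingular and $1-t$ acts invertibly on the module. Any such pairing is presented by $(1-t)(t\Theta+\Theta^T)^{-1}$ for an integer matrix $\Theta$ with $\Theta+\Theta^T$ unimodular, and $\Theta$ is unique up to S--equivalence \cite{Levine,Trotter}.

\begin{definition}\label{def:sigma}
The \emph{signature} $\sigma(L)$ is the signature of $\Theta+\Theta^T$. It is divisible by 8, since this form is even and unimodular.
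\end{definition}

\begin{lemma}\label{lem:rokhlin}
Let $H\subset B^5$ be smooth and topologically boundary-parallel, with $L(H)\in\cL_g$. Then $\Sigma=H\cup_UH_0'$ is a homology sphere, and $\sigma(L(H))\equiv8\mu(\Sigma)\pmod{16}$, where $\mu(\Sigma)\in\Z/2$ is the Rokhlin invariant.
\end{lemma}

\begin{proof}
Put $L=L(H)$. The images of $L$ and $L_0'$ in $H_1(U)$ are complementary, so $\Sigma$ is a homology sphere. Push $H_0'$ into a second copy of $B^5$, with exterior $V'$. Then $\Sigma\subset S^5$ has exterior $V\cup_XV'$, whose fundamental group is $\Z$ and whose second $\Lambda$--homology is $P/(L+L_0')$.

If $pv=\ell+\ell'$, then $pv$ bounds the sum of a chain over $V$ bounded by $\ell$ and a chain over $V'$ bounded by $\ell'$. A copy of $v'$ pushed slightly into $V$ meets this sum in $\pm\lambda(\ell,v')$. Hence the Blanchfield pairing of $\Sigma$ is $\pm b_L$.

The Blanchfield pairing is also presented by the Seifert matrix of a smooth Seifert hypersurface $F$; the computation in \cite{Levine} is homological and applies to homology spheres. Therefore $\sigma(L)=\pm\sigma(F)$. Since $F$ is spin and $\partial F=\Sigma$, the lemma follows.
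\end{proof}

\section{Constructing isotopies}\label{sec:isotopy}

We will build an $h$--cobordism between the exteriors of two handlebodies by filling in their union. The following lemma is close to the classification of 5--manifolds with free fundamental group by Kreck and Su \cite{KreckSu}. We give a direct proof.

\begin{lemma}\label{lem:fill}
Let $N$ be a closed smooth or topological 5--manifold with $\pi_1(N)=\Z$. Suppose that $H_2(N;\Lambda)$ is free, with a basis represented by disjoint spheres $S_1,\ldots,S_g$ with product neighborhoods. Then $N$ bounds a compact 6--manifold $W$ in the same category such that $N\to W$ is an isomorphism on $\pi_1$ and on $H_2(-;\Lambda)$, and $H_k(W;\Lambda)=0$ for $k\ge3$.
\end{lemma}

\begin{proof}
Let $N'$ be the result of surgery on the $S_i$, and let $Z$ be the trace. The universal coefficient spectral sequence shows that $H^2(N;\Lambda)\to\mathrm{Hom}(H_2(N;\Lambda),\Lambda)$ is onto. So the $S_i$ have algebraic duals in $H_3(N;\Lambda)$, and hence $H_2(N';\Lambda)=0$. By duality, $H_3(N';\Lambda)=0$ and $H_4(N';\Lambda)=\Z$. It follows that the complement of a circle generating $\pi_1(N')$ is homotopy equivalent to $S^1$.

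Surgery on this circle gives a homotopy 5--sphere, hence $S^5$. It contains a 3--knot whose complement is a homotopy circle. Such a knot is trivial, by Stallings \cite{Stallings} in the topological category and by Wall and Shaneson \cite{WallUnknot,Shaneson} in the smooth category. Its framed tubular neighborhood is unique (see \cite{KS2} for the topological case). Thus $N'=\partial W'$ with $W'=S^1\times B^5$.

Let $C_1,\ldots,C_g\subset N'$ be the belt spheres of the first surgery. In the topological case we may isotope their product neighborhoods to be smooth in $\partial W'$, since $S^2\times\mathbb{R}^3$ has only one smooth structure up to isotopy \cite{KS}. Choose generically immersed 3--disks $\Delta_i\subset W'$ with $\partial\Delta_i=C_i$.

The manifold $W''=W'\cup Z$ is obtained by attaching 3--handles to $W'$ along the $C_i$, and $\partial W''=N$. In the exact sequence
\[H_3(W'';\Lambda)\to H_3(W'',N;\Lambda)\to H_2(N;\Lambda)\to0,\]
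the last two modules are free of rank $g$. The surjection between them is therefore an isomorphism, and so the equivariant intersection form of $W''$ vanishes.

Apply this to the spheres formed by the $\Delta_i$ and the cores of the handles. Distinct disks have intersection number zero. The self-intersection number $m_i\in\Lambda/\{a+\bar a\}$ of $\Delta_i$ satisfies $m_i-\bar m_i=0$ \cite[Theorem 5.2]{WallBook}. Hence $m_i$ is $0$ or $1$, and we make it $0$ by adding a local double point if necessary. The Whitney trick now makes the $\Delta_i$ disjoint and embedded.

Let $W$ be the exterior of these disks in $W'$. Since $\pi_2(SO(3))=0$, the framings of the $C_i$ are unique, so $\partial W=N$. By excision, $H_2(W;\Lambda)$ is free on the meridians of the $\Delta_i$, and the higher homology vanishes. These meridians are parallel copies of the $S_i$.
\end{proof}

\begin{proposition}\label{prop:unique}
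Let $H_1,H_2\subset B^5$ be topologically boundary-parallel and compressing curve equivalent, with boundary $U$ and $L(H_1)=L(H_2)$. Then they are topologically isotopic rel.\ boundary. If both are smooth, they are smoothly isotopic rel.\ boundary.
\end{proposition}

\begin{proof}
We work in the relevant category throughout. Choose an isomorphism $h:H_1\to H_2$ extending $\id_U$. Give $H_i$ a tubular neighborhood $H_i\times D^2$, trivialized so that $H_i\times\{1\}$ lifts to the infinite cyclic cover of the exterior $V_i$. We may assume that these neighborhoods agree over $U$, by applying uniqueness of tubular neighborhoods of $U$ in a collar of $\partial B^5$ (see \cite[\S9.3]{FQ} for the topological case). Then $h\times\id$ identifies both $\partial V_1$ and $\partial V_2$ with
\[M=X\cup(H_1\times S^1),\qquad\text{where }\pi_1(M)=\Z.\]

We claim that the surjections $H_2(M;\Lambda)\to H_2(V_i;\Lambda)$ have the same kernel. The element $t$ acts trivially on $H_2(M,X;\Lambda)=H_2(H_1,U)$. So for $m\in H_2(M;\Lambda)$, the class $(1-t)m$ is the image of some $v\in P$. By \eqref{eq:V}, $H_2(V_i;\Lambda)$ is torsion-free. Hence $m$ dies in $V_i$ exactly when $v\in L(H_i)$, which proves the claim.

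Put $N=V_1\cup_M\overline{V_2}$. By the claim and Mayer--Vietoris, both inclusions $V_i\to N$ are isomorphisms on $\pi_1$ and on $H_2(-;\Lambda)$. By general position, a basis of $H_2(V_1;\Lambda)$ is represented by disjoint smooth spheres in the interior of $V_1$. They have trivial normal bundles because they lie in $B^5$.

Let $W$ be given by Lemma~\ref{lem:fill}. By \eqref{eq:V}, both maps $V_i\to W$ are homotopy equivalences, so $W$ is an $h$--cobordism rel.\ $M$. Since $\mathrm{Wh}(\Z)=0$, the 6--dimensional $s$--cobordism theorem gives an isomorphism $V_1\to V_2$ that is the identity on $M$.

Extending by $h\times\id$, we obtain an automorphism of $B^5$ that fixes the boundary and takes $H_1$ to $H_2$. It is isotopic to the identity rel.\ boundary. In the topological case this is the Alexander trick. In the smooth case it holds because $\pi_0\mathrm{Diff}_\partial(B^5)\cong\Theta_6=0$ \cite{Cerf,KM}.
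\end{proof}

\section{Generating isometries}\label{sec:algebra}

This section is purely algebraic. Let $G$ be the isometry group of $(P,\omega)$, which is also that of $(P,\lambda)$. Let $G_1$ be the subgroup of isometries that are the identity at $t=1$. We use the notation
\[z=(1+t)(1+t^{-1}),\quad R=\Z[z],\quad \fI=(1-t),\quad \fJ=(1-t^2),\quad c_0=(1+t)(z-4).\]
Then $R$ is the fixed ring of the involution, $\Lambda=R\oplus Rt$, and $z-4=t^{-1}(1-t)^2$. The solutions of $c=t\bar c$ form the set $(1+t)R$, which meets both $\fI$ and $\fJ$ in $c_0R$.

We call $\langle e_i,f_i\rangle$ the \emph{$i$th plane}, and we call the coordinates $x_i$ and $y_i$ \emph{partners}. A vector $v$ is \emph{unimodular} if its coordinates generate $\Lambda$, and \emph{isotropic} if $\omega(v,v)=0$.

\begin{definition}
Let $d_i,w_i\in G$ act on the $i$th plane by
\[d_i(x_i,y_i)=(tx_i,ty_i),\qquad w_i(x_i,y_i)=(-ty_i,x_i),\]
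and fix the other planes. Let $M\in\GL_g(\Z)$ act by $(x,y)\mapsto(Mx,M^{-T}y)$. Write $G^e$ for the group generated by all of these, and $D\subset G_1$ for the normal closure of the $d_i$ in $G^e$.
\end{definition}

Note that $w_i^2d_i^{-1}$ acts as $-1$ on the $i$th plane. If $\omega$ vanishes on the span of $u$ and $v$, and $c\in(1+t^{-1})R$, there are isometries
\[E(u,v):s\mapsto s+\omega(s,u)v+t^{-1}\omega(s,v)u,\qquad T(u,c):s\mapsto s+c\,\omega(s,u)u.\]
We single out those built from basis vectors.
\begin{itemize}
\item A \emph{short move} involves coordinates $\xi,\eta$ from different planes, with partners $\xi',\eta'$, and a parameter $a\in\Lambda$. It adds $a\eta$ to $\xi$, and adds a unit multiple of $\bar a\xi'$ to $\eta'$. For instance, $E(f_j,ae_i)$ adds $ax_j$ to $x_i$ and $-\bar ay_i$ to $y_j$. The others are its conjugates by $w_i$ and $w_j$.
\item A \emph{long move} has a parameter $c\in(1+t)R$. It adds $cy_i$ to $x_i$, or adds $t^{-1}cx_i$ to $y_i$.
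\end{itemize}
A move has \emph{level} $\fI$ or $\fJ$ if its parameter lies in that ideal. Such a move preserves every vector modulo the ideal.

\begin{lemma}\label{lem:moves}
If $g\geq2$, all moves lie in $G^e$, and all moves of level $\fI$ lie in $D$.
\end{lemma}

\begin{proof}
The isometry $E(f_j,ae_i)$ is additive in $a$ and lies in $\GL_g(\Z)$ when $a=1$. Conjugation by $d_i$ multiplies $a$ by $t$. So this isometry lies in $G^e$ for all $a$, and in $D$ when $a\in\fI$. This deals with short moves.

If $v$ is isotropic and orthogonal to the $j$th plane, then $E(e_j,v)$ fixes $v$ and sends $f_j$ to $f_j-tv$. Hence, for $r\in R$,
\begin{equation}\label{eq:comm}
E(e_j,v)\,E(f_j,rv)\,E(e_j,v)^{-1}=E(f_j,rv)\,T\big(v,-(1+t^{-1})r\big).
\end{equation}
Taking $v=e_i$ or $f_i$ gives the long moves. Those of level $\fI$ come from $r\in(z-4)R\subset\fI$.
\end{proof}

We next record three tools.

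\begin{lemma}\label{lem:clear}
Let $v,v'$ be isotropic vectors that both have $y_i=1$. Then $v$ is carried to $v'$ by moves that fix $e_i$ and act trivially on $e_i^\perp/e_i$. If $v\equiv v'$ modulo $\fI$ or $\fJ$, the moves can be chosen of that level.
\end{lemma}

\begin{proof}
Use short moves that add multiples of $y_i$ to make the coordinates outside the $i$th plane agree. By isotropy, the difference $c$ of the $x_i$--coordinates then satisfies $c=t\bar c$. A long move removes it.
\end{proof}

\begin{lemma}\label{lem:avoid}
Let $\xi$ be a coordinate of a vector, with partner $\xi'$, and let $\mathcal C$ be the set of its coordinates in some of the other planes. Let $\mathcal S$ be a finite set of prime ideals containing $\xi'$. Suppose that no member of $\mathcal S$ contains $\fJ$ or contains $\{\xi\}\cup\mathcal C$. Then short moves of level $\fJ$ put $\xi$ outside every member of $\mathcal S$. These moves change only $\xi$ and the members of $\mathcal C$, the latter by multiples of $\xi'$.
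\end{lemma}

\begin{proof}
Modulo $\xi'$, such moves add an arbitrary element of the ideal $\fJ\cdot(\mathcal C)$ to $\xi$. Apply the coset form of prime avoidance \cite[Theorem 124]{Kaplansky}.
\end{proof}

\begin{lemma}\label{lem:arith}
If $\theta>1$ is a real algebraic number and $\cO=\Z[\theta^{\pm1}]$, then $\SL_2(\cO)$ is generated by elementary matrices.
\end{lemma}

\begin{proof}
The normalization $\widetilde\cO$ is a ring of $S$--integers with a real embedding and infinitely many units. Vaserstein \cite{Vaserstein} and Liehl \cite{Liehl} proved the following for any nonzero ideal $\ff$ of such a ring: the elementary matrices with off-diagonal entries in $\ff$ generate a group containing every element of $\SL_2(\widetilde\cO)$ congruent to the identity modulo $\ff^2$. Take $\ff\subset\cO$ to be the conductor. The ring $\cO/\ff^2$ is finite, so $\SL_2(\cO/\ff^2)$ is generated by elementary matrices. The lemma follows.
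\end{proof}

We will also use Hilbert's irreducibility theorem in the following form. If $a,b\in\Q[t^{\pm1}]$ are coprime and $b$ has at least two terms, then $a+sb$ is irreducible for infinitely many positive and infinitely many negative integers $s$.

The key step is the next proposition. The idea is to make one coordinate so special that, modulo this coordinate, the long moves in another plane generate the group in Lemma~\ref{lem:arith}.

\begin{proposition}\label{prop:transitive}
Let $g\ge2$, and let $v$ be unimodular and isotropic with $v\equiv e_1\pmod\fI$. Then $v\in De_1$.
\end{proposition}

\begin{proof}
We keep the names $x_i,y_i$ for the coordinates as $v$ is modified.

\smallskip\noindent\emph{Step 1: normalization at $t=-1$.}
At $t=-1$, the coordinate $x_1$ is odd, the others are even, and short moves of level $\fI$ have arbitrary even parameters. Choose $v$ in its $D$--orbit to minimize $|x_1(-1)|$. Adding multiples of $x_1$, arrange that $|\eta(-1)|<|x_1(-1)|$ for each coordinate $\eta$ outside the first plane. Then $\eta(-1)=0$, since otherwise adding a multiple of $\eta$ would decrease $|x_1(-1)|$.

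Isotropy now gives $y_1(-1)=0$, and unimodularity gives $x_1(-1)=\pm1$. After applying $d_1$ if necessary, $v\equiv e_1\pmod\fJ$.

A short move takes $e_1$ to $e_1+f_2$, and $D$ is normal in $G^e$. So it suffices to assume that
\[v\equiv e_1+f_2\pmod\fJ\]
and to carry $v$ to $e_1+f_2$ by moves of level $\fJ$. From now on all moves have this level. In particular $x_1\equiv y_2\equiv1\pmod\fJ$ throughout. So no prime ideal containing $x_1$ or $y_2$ contains $1+t$, $1-t$ or $c_0$, and no prime integer divides $x_1$ or $y_2$.

\smallskip\noindent\emph{Step 2: general position.}
We arrange that $\fb=(y_2,\,y_1\bar y_2)$ has finite index in $\Lambda$ and that $x_1$ is a unit modulo $\fb$. Recall that two elements of $\Lambda$ with no common prime factor generate an ideal of finite index.

By Lemma~\ref{lem:avoid}, make $y_1$ coprime to $x_1$. Then add $st^{-1}c_0x_1$ to $y_1$, with $s\in\Z$. Each prime factor of $y_2$ divides the result for at most one $s$. So we can make $y_1$ nonzero and coprime to $y_2$, and then $(y_1,y_2)$ contains a positive integer $n$. Apply Lemma~\ref{lem:avoid} to $x_1$ and the maximal ideals containing $(y_1,y_2)$. This preserves $y_1$ and the ideal $(y_1,y_2)$, and makes $x_1$ a unit modulo that ideal.

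Next add $snt^k(1-t^2)y_1$ to $y_2$, where $k$ is so large that every new term has higher degree than every old term. This changes $x_1$ by a multiple of $n$, so the properties just obtained persist. Choose a large integer $s$ for which the new $y_2$ is irreducible. Its highest and lowest coefficients have different absolute values, so it does not divide $\bar y_2$. It does not divide $y_1$ either. Hence $\fb$ has finite index.

Finally, add $c_0ry_1$ to $x_1$, with $r\in R$ chosen as follows. Let $\fm\supset\fb$ be maximal, and put $\fn=\fm\cap R$. If $y_1\in\fm$, then $x_1\notin\fm$ for every choice of $r$. Otherwise, at most one class of $r$ modulo $\fn$ puts the new $x_1$ in $\fm$. At most two maximal ideals lie over $\fn$. If there are two, both have residue field $R/\fn$, and this is not $\mathbb F_2$ because $1-t\notin\fm$. So some class of $r$ modulo $\fn$ works for all $\fm$ over $\fn$. The Chinese remainder theorem gives an $r$ that makes $x_1$ a unit modulo $\fb$.

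\smallskip\noindent\emph{Step 3: choosing $x_1$.}
Without changing $y_1$ or $y_2$, we can add to $x_1$ any element of $\fJ y_2+c_0Ry_1$. For $a\in\Lambda$,
\[c_0y_1\bar y_2a=c_0y_1(\bar y_2a+y_2\bar a)-c_0y_1\bar a\,y_2\ \in\ c_0Ry_1+\fJ y_2.\]
Since $c_0\Lambda=(1-t)\fJ$ and $1-t$ is invertible modulo $y_2$, we can add any element of $\fJ\fb=\fJ\cap\fb$. So we may replace $x_1$ by any $x$ with $x\equiv1\pmod\fJ$ and $x\equiv x_1\pmod\fb$.

Let $\fa=\fb\cap R$, an ideal of finite index in $R$, and let $\delta=z(z-4)$, which generates $\fJ\cap R$. The element $y_2\bar y_2\in\fa$ is $1$ modulo $\delta$, so $\delta$ is invertible modulo $\fa$.

Lift the class of $x_1$ in $\Lambda/\fb$ to a unit $\beta_1+\gamma_1t$ of the finite ring $\Lambda/\fa\Lambda$. The pair $(\beta_1,\gamma_1)$ is unimodular over the finite ring $R/\fa$, so it is obtained from $(1,0)$ by elementary matrices. Lift these to elementary matrices with off-diagonal entries in $\delta R$. We obtain $\beta,\gamma\in R$ with
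\[\beta R+\gamma R=R,\qquad(\beta,\gamma)\equiv(1,0)\bmod\delta,\qquad(\beta,\gamma)\equiv(\beta_1,\gamma_1)\bmod\fa.\]
Let $m$ be a positive integer in $\fa$. If $\gamma=0$, then $\beta=1$, and we replace $\gamma$ by $m\delta$. The three conditions also persist when $\beta$ is replaced by $\beta+sm\delta\gamma$ with $s\in\Z$.

The elements $\beta+\gamma t$ and $\delta\gamma$ are coprime. Fix a real number $t_0>1$ at which $\delta\gamma\neq0$. By Hilbert's theorem, we can choose $s$ so that, after the replacement, $x=\beta+\gamma t$ is irreducible, does not divide $y_2$, and is negative at $t_0$. As $x(1)=1$, the element $x$ is prime in $\Lambda$ and has a real root $\theta>1$. Replace $x_1$ by $x$, and put
\[\cO=\Lambda/(x)\cong\Z[\theta^{\pm1}].\]
The map $R\to\cO$ is onto. Indeed, under $\Lambda/R\cong R$, the elements $x$ and $tx$ go to $\gamma$ and $\beta+(z-2)\gamma$, which generate $R$.

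\smallskip\noindent\emph{Step 4: reduction modulo $x_1$.}
We claim that no maximal ideal $\fm$ contains all the coordinates other than $y_1$. Otherwise $y_1\notin\fm$, and isotropy gives $y_1\bar x\in\fm$. So $\fm$ contains $x-\bar x=\gamma(t-t^{-1})$. Hence it contains $\gamma$, and then $\beta$, which is a contradiction.

The ideal $(x,y_2)$ has finite index. Apply Lemma~\ref{lem:avoid} to $x_2$ and the maximal ideals containing $(x,y_2)$, using only the planes $3,\ldots,g$. (For $g=2$ there is nothing to do.) Now the pair $(x_2,y_2)$ is unimodular over $\cO$.

Since $c_0$ is a unit in $\cO$ and $R\to\cO$ is onto, the long moves of level $\fJ$ in the second plane induce all elementary matrices over $\cO$. By Lemma~\ref{lem:arith}, we can arrange that $y_2\equiv1\pmod x$. Then $y_2-1\in x_1\fJ$, so a short move makes $y_2=1$. Lemma~\ref{lem:clear} now carries $v$ to $e_1+f_2$.
\end{proof}

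It remains to deal with isometries of a single plane.

\begin{lemma}\label{lem:plane}
Every isometry of the first plane is a power of $w_1$ times a matrix
\[\begin{pmatrix}p&(1+t)r\\(1+t^{-1})r'&p'\end{pmatrix},\qquad p,p',r,r'\in R,\quad pp'-zrr'=1.\]
If $g\ge2$, its extension by the identity lies in $G^e$.
\end{lemma}

\begin{proof}
An isometry $A$ is symplectic at $t=1$, so $\det A$ is a power of $t=\det w_1$. We may therefore assume that $\det A=1$. The condition that $A$ preserves $\omega$ then reads $\bar A=\mathrm{diag}(t,1)^{-1}A\,\mathrm{diag}(t,1)$, which gives the stated form.

For the second claim we may take $g=2$. Let $\Delta$ multiply the $x$--coordinates by $1+t$ and fix the $y$--coordinates. On the first plane,
\[\Delta^{-1}A\Delta=\begin{pmatrix}p&r\\zr'&p'\end{pmatrix}.\]
After multiplying $A$ by a sign and a long move, this matrix is the identity modulo $z$. Extended by the identity, it lies in the kernel of $\Sp_4(R)\to\Sp_4(\Z)$, for the form $\omega_0(v,v')=\sum_i(x_iy_i'-y_ix_i')$.

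By a theorem of Grunewald, Mennicke and Vaserstein \cite{GMV}, the group $\Sp_4(\Z[z])$ is generated by elementary symplectic matrices. Each of these is a product of transvections
\[\tau_u(a):v\mapsto v+a\,\omega_0(v,u)u,\qquad u\in\Z^4,\ a\in R.\]
Write $\tau_u(a)=\tau_u(a(0))\,\tau_u(a-a(0))$ and conjugate the constant factors to one end. This shows that the kernel is generated by the $\tau_u(za)$ with $u\in\Z^4$ and $a\in R$.

Since $\omega(\Delta v,\Delta u)=(1+t)\omega_0(v,u)$, we have $\Delta\tau_u(za)\Delta^{-1}=T(\Delta u,c)$ with $c=(1+t^{-1})a$. So it suffices to show that $T(\Delta u,c)\in G^e$. After conjugating by $\GL_2(\Z)$, we may assume that $\Delta u=u_1+kf_2$, with $u_1$ isotropic in the first plane and $k\in\Z$. Then
\[T(\Delta u,c)=T(u_1,c)\,T(f_2,k^2c)\,E(f_2,kcu_1).\]
An isometry that fixes $e_2$ and acts trivially on $e_2^\perp/e_2$ is determined by the image of $f_2$. It therefore lies in $G^e$ by Lemma~\ref{lem:clear}. So $E(e_2,v)$ lies in $G^e$ for each isotropic $v$ in the first plane, and conjugating by $w_2$ gives the same for $E(f_2,v)$. By \eqref{eq:comm}, $T(u_1,c)$ lies in $G^e$ as well. The remaining factor is a long move.
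\end{proof}

\begin{theorem}\label{thm:algebra}
Let $g\ge2$.
\begin{enumerate}
\item Every element of $G_1$ is an element of $D$ times an element of $G_1$ supported in one plane, and the plane can be prescribed.
\item $G=G^e$.
\item If $g\ge3$, then $[G,G_1]\subset D$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $A\in G_1$. By Proposition~\ref{prop:transitive}, after multiplying by an element of $D$, the isometry $A$ fixes $e_1$. Then $Af_1$ has $y_1=1$, so by Lemma~\ref{lem:clear} we can make $A$ fix $f_1$ too. Repeat this in the remaining planes until only one is left. The planes can be taken in any order.

(ii) Let $A\in G$ and $v=Ae_1$. The integer vector $v(1)$ is primitive. Isotropy says that $\sum x_i\bar y_i\in(1+t)R$, so $\sum x_i(1)y_i(1)$ is even.

Choose $v$ in its $G^e$--orbit so that the least absolute value of a nonzero coordinate of $v(1)$ is minimal. We may assume that this coordinate is $x_1$. By minimality, short moves make the coordinates of $v(1)$ outside the first plane zero, and a long move then makes $y_1(1)\in\{0,\pm x_1(1)\}$. Primitivity and parity give $v(1)=\pm e_1$, and we can correct the sign.

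Proposition~\ref{prop:transitive} and Lemma~\ref{lem:clear} now let us make $A$ fix the first plane. Repeating this, we reduce $A$ to an isometry of one plane, which lies in $G^e$ by Lemma~\ref{lem:plane}.

(iii) By (ii), $D$ is normal in $G$, and $G$ is generated by elements supported in at most two planes. By (i), any element of $G_1$ is congruent modulo $D$ to one supported in a third plane.
\end{proof}

\section{Constructing diffeomorphisms}\label{sec:diffeo}

Let $\cD\subset\Mod(U)\times G$ be the group of pairs $(\varphi,A)$ induced by diffeomorphisms of $(S^4,U)$ that preserve both orientations, together with a lift to the infinite cyclic cover. Let $\cT\subset\Mod(U)$ be the Torelli group. By the naturality in Lemma~\ref{lem:model}, a pair $(\varphi,A)\in\cD$ has $\varphi\in\cT$ if and only if $A\in G_1$.

Let $q:H_1(U;\Z/2)\to\Z/2$ be the Rokhlin quadratic form. It vanishes on the meridians of $H_0$ and $H_0'$, so its Arf invariant is zero. We write $\Mod(U,q)$ for its stabilizer, which contains $\cT$.

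\begin{theorem}[\cite{Hirose}]\label{thm:hirose}
The image of $\cD$ in $\Mod(U)$ is $\Mod(U,q)$.
\end{theorem}

View $(S^4,U)$ as a connected sum of $g$ unknotted tori. The $i$th summand lies in a 4--ball $B_i$ whose boundary meets $U$ in an unknotted circle. The spheres $e_i$ and $f_i$ lie inside $B_i$, and the other basis spheres lie outside it.

\begin{lemma}\label{lem:realize}
For $g\geq2$, the projection $\cD\to G$ is onto, and $(1,A)\in\cD$ for all $A\in D$.
\end{lemma}

\begin{proof}
Identify a collar of $\partial B_i$ with $S^3\times[0,1]$, meeting $U$ in $C\times[0,1]$ for a great circle $C$. Rotate $S^3\times\{s\}$ about the axis $C$ through the angle $2\pi s$. This diffeomorphism fixes $U$ pointwise. It has a lift that is the identity over the outside of the collar and is $t^{\pm1}$ over the inside. So $(1,d_i)\in\cD$.

Handle slides and handle flips give diffeomorphisms of $(S^3,H_0)$ that induce all of $\GL_g(\Z)$ on $H_1(H_0)$. They preserve linking numbers, so they act on $H_1(H_0')$ by the inverse transpose. Extend them over $B_+$ and $B_-$. By the description of $P$ in Lemma~\ref{lem:model}, the extensions realize $\GL_g(\Z)\subset G$.

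For $w_i$, consider the Clifford torus in $S^4\subset\mathbb C^2\times\mathbb R$ and the map $(z_1,z_2,s)\mapsto(\bar z_2,z_1,-s)$. This map preserves the orientations of $S^4$ and of the torus, and it exchanges the two solid tori. It has a fixed point on the torus. Isotope it, as a map of pairs, to be the identity near that point, and use it on the $i$th summand. The resulting isometry fixes the other planes and exchanges $e_i$ and $f_i$ up to units. It is therefore $\pm t^kw_i$ on the $i$th plane. Combining it with powers of $d_i$, we realize $\pm w_i$, hence $-1$ on this plane, and hence $w_i$.

By Theorem~\ref{thm:algebra}(ii), the projection is onto. It follows that $\{A:(1,A)\in\cD\}$ is normal in $G$. This subgroup contains the $d_i$, so it contains $D$.
\end{proof}

By Theorem~\ref{thm:hirose}, the group $\cN=\{\varphi:(\varphi,\id)\in\cD\}\subset\cT$ is normal in $\Mod(U,q)$. It measures how far we can correct a diffeomorphism on $U$ without changing its action on $P$.

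\begin{proposition}\label{prop:torelli}
If $g\ge3$, then $\cN$ has index at most two in $\cT$.
\end{proposition}

\begin{proof}
Given $\varphi\in\cT$ and $\psi\in\Mod(U,q)$, choose $(\varphi,A),(\psi,A')\in\cD$. Theorem~\ref{thm:algebra}(iii) gives $[A',A]\in D$, so $[\psi,\varphi]\in\cN$ by Lemma~\ref{lem:realize}. Thus $\cT/\cN$ is central in $\Mod(U,q)/\cN$.

By Johnson \cite{Johnson}, for $g\geq3$ the group $\cT$ is generated by the products of Dehn twists $\rho=t_at_b^{-1}$, where $a$ and $b$ are nonseparating curves that together bound a two-holed torus $Z\subset U$. There are two cases.

\smallskip\noindent\emph{Case 1: $Z$ contains a one-holed torus $Y$ on which $q$ has Arf invariant $0$.}
We show that $\rho\in\cN$. Both $Y$ and its complement have geometric symplectic bases on which $q$ vanishes. So after conjugating by $\Mod(U,q)$, we may assume that $Y=U\cap B_1$.

Let $U'$ be the surface obtained by removing the first summand. On $U'$, the curves $a$ and $b$ bound an annulus containing the disk $U'\cap B_1$. We may take $B_1$ to be small and the annulus to be thin. Slide $B_1$ once around the annulus, inside a thin neighborhood $S^1\times B^3$ of its core. This gives a diffeomorphism of $(S^4,U')$ that is the identity on $B_1$, and hence a diffeomorphism of $(S^4,U)$. It induces $\rho^{\pm1}$ on $U$.

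Its support misses the spheres $e_j,f_j$ with $j\geq2$, and over $B_1$ any lift is a deck transformation. So it induces a power of $d_1$ on $P$. By Lemma~\ref{lem:realize}, $\rho\in\cN$.

\smallskip\noindent\emph{Case 2: every one-holed torus in $Z$ has Arf invariant $1$.}
Then $q(a)=0$. Otherwise, band-summing a basis curve of such a torus with $a$ would produce one of Arf invariant $0$.

Choose a geometric symplectic basis $a_i,b_i$ of $U$ as follows. The curves $a_1,b_1$ lie in $Z$. The curve $a_2$ is $a$, and $b_2$ meets each of $a$ and $b$ once. The remaining curves lie outside $Z$. Then $q(a_1)=q(b_1)=1$. Twisting $b_2$ about $a$ if necessary, we get $q(b_2)=0$. The remaining curves span a subspace of Arf invariant $1$. So we can choose them with $q(a_3)=q(b_3)=1$ and $q(a_j)=q(b_j)=0$ for $j>3$.

Any two such configurations are related by an orientation-preserving diffeomorphism of $U$, which must preserve $q$. Hence all the maps $\rho$ in Case 2 are conjugate in $\Mod(U,q)$. This includes $\rho^{-1}=t_bt_a^{-1}$. By centrality, they all represent a single element of $\cT/\cN$, which is its own inverse. This element generates $\cT/\cN$.
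\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The two conditions are necessary by isotopy extension. For sufficiency, use Lemma~\ref{lem:standard} to assume that the common boundary is $U$, and apply Proposition~\ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
The first statement is part of Lemma~\ref{lem:realize}. Now let $g\ge3$.

For $\varphi\in\cT$, let $\mu(\varphi)$ be the Rokhlin invariant of the homology sphere obtained by regluing $H_0$ to $H_0'$ using $\varphi$, as in Birman--Craggs \cite{BC}. Every genus--$g$ Heegaard splitting of a homology sphere arises in this way. So the Poincar\'e sphere gives an element $\varphi_0\in\cT$ with $\mu(\varphi_0)=1$.

Suppose that $(\varphi,A)\in\cD$ is induced by $\Phi$, with $\varphi\in\cT$. Applying Lemma~\ref{lem:rokhlin} to $\Phi(H_0)$ gives
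\begin{equation}\label{eq:mu}
\sigma(AL_0)\equiv8\mu(\varphi)\pmod{16}.
\end{equation}
Taking $\varphi=1$ shows that the conditions in the theorem are necessary. Since $\sigma(L_0)=0$, it also follows that $\varphi_0\notin\cN$. Hence $\cT=\cN\sqcup\varphi_0\cN$ by Proposition~\ref{prop:torelli}.

Let $A\in G_1$. By Lemma~\ref{lem:realize}, some pair $(\varphi,A)$ lies in $\cD$, and $\varphi\in\cT$. Correcting by $\cN$, we find that $(1,A)$ or $(\varphi_0,A)$ lies in $\cD$. If $16\mid\sigma(AL_0)$, then \eqref{eq:mu} excludes the second possibility. Finally, a diffeomorphism that induces the trivial mapping class on $U$ can be isotoped, preserving $U$, to fix $U$ pointwise.
\end{proof}

\begin{lemma}\label{lem:orbit}
For every $g$, we have $\cL_g=G_1L_0$.
\end{lemma}

\begin{proof}
Let $L\in\cL_g$. Finitely generated projective $\Lambda$--modules are free \cite{Swan}, so $L$ has a basis $e_i'$. Choose $f_j''$ with $\omega(e_i',f_j'')=\delta_{ij}$. Each value $\omega(v,v)$ has the form $b-t\bar b$, so the matrix $\omega(f_i'',f_j'')$ can be written as $C-t\bar C^T$. The vectors $e_i'$ and $f_i'=f_i''-\sum_kC_{ik}e_k'$ then have the same Gram matrix as the standard basis. Thus $L=AL_0$ for some $A\in G$.

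The matrix $A(1)$ preserves the image of $L_0$. After multiplying $A$ on the right by an element of $\GL_g(\Z)$, it is $(x,y)\mapsto(x+By,y)$ for a symmetric integer matrix $B$. The diagonal of $B$ is even because the $Af_j$ are isotropic. So $B=Q+Q^T$ for an integer matrix $Q$. Multiply $A$ on the right by the isometry $(x,y)\mapsto(x-(Q+tQ^T)y,y)$, which preserves $L_0$. The result lies in $G_1$. The reverse inclusion is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
By Lemma~\ref{lem:orbit}, write $L=AL_0$ with $A\in G_1$. Part (iii) then follows from Theorem~\ref{thm:diffeo}, by taking the image of $H_0$.

For (i), we use the following case of a theorem of Conway and Powell \cite[Theorem 1.10]{CP}. Let $X$ be a compact spin 4--manifold with $\pi_1(X)=\Z$, such that $\pi_1(\partial X)\to\pi_1(X)$ is onto and $H_1(\partial X;\Lambda)$ is torsion. Let $A$ be an isometry of $\lambda$ for which $(A^*)^{-1}$ induces the identity on the cokernel of the adjoint of $\lambda$. Then $A$ is induced by a homeomorphism of $X$ that is the identity on $\partial X$.

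In our case the cokernel is $P^*/(1-t)P^*$, so this applies to every $A\in G_1$. Extend the homeomorphism by the identity over the tubular neighborhood of $U$, and let $H$ be the image of $H_0$.

For (ii), suppose first that $H$ is isotopic to a smooth handlebody in $B^5$. The union of that handlebody with $H_0'$ is $S^3$, so $16\mid\sigma(L)$ by Lemma~\ref{lem:rokhlin}. Uniqueness is Proposition~\ref{prop:unique}.

Conversely, suppose that $16\mid\sigma(L)$. Give $H$ the smooth structure of $H_0$, so that the boundary of its exterior $V$ is smooth. The obstruction to extending this structure over $V$ is the Kirby--Siebenmann class \cite{KS} in
\[H^4(V,\partial V;\Z/2)\cong H_1(V;\Z/2)=\Z/2.\]

Let $\widehat H$ be the boundary sum of $H$ with three standard solid tori. Its exterior $\widehat V$ is obtained by gluing a smooth manifold to $V$ along $S^1\times B^3\subset\partial V$. So the obstruction for $\widehat V$ is the image of the obstruction for $V$ under the isomorphism $H_1(V;\Z/2)\to H_1(\widehat V;\Z/2)$. By Mayer--Vietoris,
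\begin{equation}\label{eq:stab}
L(\widehat H)=L(H)\oplus\langle e_{g+1},e_{g+2},e_{g+3}\rangle,
\end{equation}
and this Lagrangian has the same pairing and signature as $L$. By (iii) and the proof of Proposition~\ref{prop:unique}, $\widehat V$ is homeomorphic to the exterior of a smooth handlebody, by a map that is a diffeomorphism on the boundary. Hence both obstructions vanish.

Smooth $V$ rel.\ boundary and glue $H\times D^2$ back in. We obtain a smooth structure on $B^5$ that is standard on the boundary and in which $H$ is smooth. Capping off with a ball gives a smooth homotopy 5--sphere, which is $S^5$. By the disk theorem, our smooth manifold is therefore diffeomorphic to the standard $B^5$ rel.\ boundary. The diffeomorphism is a homeomorphism of $B^5$ that fixes the boundary and takes $H$ to a smooth handlebody. The Alexander trick supplies the isotopy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
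Part (i) is immediate from Theorem~\ref{mainthm}. For (ii), note that the boundary sum determines the compressing curves of the original handlebody. As in \eqref{eq:stab}, it also determines its Lagrangian.

For (iii), first take $g=3$, and choose $(\varphi_0,A)\in\cD$ with $\varphi_0$ as in the proof of Theorem~\ref{thm:diffeo}. By Theorem~\ref{thm:algebra}(i) and Lemma~\ref{lem:realize}, we may assume that $A$ is supported in the first plane. Then $AL_0=\ell\oplus\langle e_2,e_3\rangle$ with $\ell\in\cL_1$, and \eqref{eq:mu} gives $\sigma(\ell)\equiv8\pmod{16}$.

For $s\in\Z$, the long move adding $st^{-1}c_0x_1$ to $y_1$ lies in $G_1$ and fixes $L_0'$. It therefore preserves the signature. These moves carry $\ell$ to infinitely many distinct members of $\cL_1$. Taking sums with $\langle e_2,\ldots,e_g\rangle$ gives such a family in every genus $g\ge1$. Now apply Theorem~\ref{thm:realize}(i) and (ii).

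For (iv), Lemmas~\ref{lem:orbit} and~\ref{lem:plane} show that each member of $\cL_1$ is spanned by a vector
\[pe_1+(1+t^{-1})rf_1,\qquad p,r\in R,\]
or by its image under $w_1$. The second option is impossible, since the $e_1$--coordinate would be even at $t=1$. The displayed vector is always isotropic, and it is unimodular exactly when $p$ and $zr$ generate $R$. Since $z=4$ at $t=1$, its span lies in $\cL_1$ exactly when, in addition, $p(4)=\pm1$ and $r(4)=0$. The span determines the vector up to sign, and we fix the sign by requiring $p(4)=1$.
\end{proof}

\begin{remark}
The hypothesis $g\geq3$ enters only through Proposition~\ref{prop:torelli}, which uses Theorem~\ref{thm:algebra}(iii) and Johnson's generators. In genus 2, Theorem~\ref{thm:diffeo} and Lemma~\ref{lem:orbit} still realize every $L\in\cL_2$ by a smooth handlebody in $S^4$, but we control its compressing curves only up to the Torelli group.

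A negative answer to Question~\ref{question} would give a smooth handlebody in $B^5$ that is topologically, but not smoothly, boundary-parallel. By Theorem~\ref{thm:realize}, any such example would become smoothly boundary-parallel after boundary sum with $3-g$ standard solid tori.
\end{remark}

\end{document}
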